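\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\bP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\hhat}{\widehat h}

\begin{document}

\title[Wieferich Primes in Dynamical Sequences]{Finiteness of Wieferich
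Primes in Dynamical Sequences over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37P30; Secondary 37F46, 11G50}

\begin{abstract}
Let $K$ be a function field over $\Qbar$, let $\varphi\in K(z)$ have degree
at least $2$, and let $\alpha\in\bP^1(K)$. We prove that $\alpha$ meets the
preperiodic points of $\varphi$ transversally at all but finitely many
primes, provided that $\alpha$ is active at some parameter where the family
$\varphi$ is stable. In every non-isotrivial one-parameter family, this
hypothesis holds for an open dense set of translates of $\alpha$. Apart from
repeated factors forced by $\varphi$ itself, all the differences
$\varphi^{m+n}(\alpha)-\varphi^m(\alpha)$ are then squarefree outside a
single finite set of primes. We prove similar results for the sequences
$\varphi^n(\alpha)-\beta$ and for certain critical orbits. This extends a
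theorem of Corvaja--Demeio--Masser--Zannier and Ulmer--Urz\'ua from Latt\`es
maps to arbitrary families of rational maps.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We write $f^n$ for the $n$-th iterate of a rational function $f$. A
preperiodic point $z$ has \emph{portrait} $(m,n)$ if $f^m(z)$ is the first
periodic point in its orbit and $n$ is the length of the cycle that it
reaches.

Fix an embedding $\Qbar\subset\C$. Let $\Lambda$ be a smooth irreducible
quasi-projective variety over $\Qbar$ of dimension $r\geq1$, with function
field $K$. The main case is that of a curve. By a \emph{prime} we mean an
irreducible hypersurface $\fp\subset\Lambda$. Let $\varphi\in K(z)$ have
degree $d\geq2$ and let $\alpha\in\bP^1(K)$. After shrinking $\Lambda$, which
discards finitely many primes, we assume that $\alpha$ is a morphism
$\Lambda\to\bP^1$ and that $\varphi$ is given by two forms with regular
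coefficients and invertible resultant. Each parameter
$\lambda\in\Lambda(\C)$ then gives a map $\varphi_\lambda$ of degree $d$.

For distinct $x,y\in\bP^1(K)$, let $i_\fp(x,y)$ be the multiplicity of $\fp$
in the pull-back of the diagonal by $(x,y)$. If $x,y\in K$, then
$\ord_\fp(x-y)\leq i_\fp(x,y)$, with equality when $x$ and $y$ are integral
at $\fp$.

The prime factors of $\varphi^{m+n}(\alpha)-\varphi^m(\alpha)$ were studied
by Ingram and Silverman \cite{IS} and by Faber and Granville \cite{FG}. Over
function fields of curves, Gratton, Nguyen and Tucker \cite{GNT13} found
squarefree primitive divisors of $\varphi^n(\alpha)$. Ghioca, Nguyen and
Tucker \cite{GNT18} used Yamanoi's theorem \cite{Yam} to show that, with
natural exceptions, each portrait $(m,n)$ occurs at \emph{some} prime where
$\varphi^{m+n}(\alpha)-\varphi^m(\alpha)$ has a simple zero. Height
inequalities of this kind compare the repeated factors with $d^{m+n}$, and so
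they leave room for new repeated factors for every $(m,n)$. We ask whether
the repeated factors, for all $(m,n)$ together, involve only finitely many
primes.

\begin{defi}\label{def:wieferich}
For $m\geq0$ and $n\geq1$, let $\cP_{m,n}\subset\Lambda\times\bP^1$ be the
hypersurface $\varphi_\lambda^{m+n}(z)=\varphi_\lambda^m(z)$ with its reduced
structure. Suppose that $\alpha$ is not preperiodic. A prime $\fp$ is a
\emph{Wieferich prime} of $(\varphi,\alpha)$ if it has multiplicity at least
$2$ in the divisor $\alpha^*\cP_{m,n}$ for some $(m,n)$.
\end{defi}

The name comes from the classical Wieferich primes, which are the odd $p$
such that $2$ is congruent modulo $p^2$ to a root of unity in $\Z_p$.

Finiteness is known for Latt\`es families. Indeed, Corvaja, Demeio, Masser
and Zannier \cite{CDMZ} and Ulmer and Urz\'ua \cite{UU21,UU22} proved that a
non-torsion section of a non-isotrivial elliptic surface is tangent to torsion
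multisections at only finitely many points. There are also transversality
theorems for critical points, beginning with Gleason's theorem for $z^2+t$;
see \cite{Eps,LSvS}. These concern the whole space of rational maps and
certain dynamically defined subspaces. They do not say how an arbitrary curve
in that space meets the critical orbit relations.

To state our results we need two notions from complex dynamics.

\begin{defi}\label{def:active}
The point $\alpha$ is \emph{passive} at $\lambda_0\in\Lambda(\C)$ if the maps
$\lambda\mapsto\varphi_\lambda^n(\alpha(\lambda))$ form a normal family near
$\lambda_0$, and \emph{active} otherwise. The parameter $\lambda_0$ is
\emph{stable} if the Julia set $J_\lambda$ of $\varphi_\lambda$ moves
holomorphically near $\lambda_0$.
\end{defi}

\begin{thm}\label{thm:main}
Suppose that $\alpha$ is active at some stable parameter.
\begin{itemize}
\item[(a)] The pair $(\varphi,\alpha)$ has only finitely many Wieferich
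primes.
\item[(b)] Among the primes modulo which $\alpha$ is preperiodic, only
finitely many lie in the branch locus of one of the projections
$\cP_{m,n}\to\Lambda$.
\end{itemize}
\end{thm}

Recall that a point is \emph{exceptional} if its backward orbit is finite, as
$\infty$ is for a polynomial.

\begin{cor}\label{cor:squarefree}
Suppose in addition that, over $\overline K$, no multiplier of $\varphi$ is a
root of unity and every preperiodic critical point is exceptional. Then there
is a finite set of primes $S$ such that
\[
i_\fp\big(\varphi^{m+n}(\alpha),\varphi^m(\alpha)\big)\leq1
\qquad\text{for all $m\geq0$, $n\geq1$ and $\fp\notin S$.}
\]
\end{cor}

The hypothesis of Theorem~\ref{thm:main} can be checked at a single
parameter, and it holds for most starting points in the following sense.

\begin{prop}\label{prop:dense}
Let $\Lambda$ be a curve, let $\varphi$ be non-isotrivial, and let $\alpha$
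be a regular function on $\Lambda$. The set of $s\in\C$ such that $\alpha+s$
is active at some stable parameter is open and dense.
\end{prop}

So Theorem~\ref{thm:main} applies to $\alpha+s$ for every algebraic $s$
outside a nowhere dense subset of $\C$. The next example shows that some
hypothesis is necessary.

\begin{example}\label{eg:necessary}
Let $\varphi(z)=z^2+t$ and $\alpha=t$. Then
$\varphi^n(\alpha)-\alpha=\varphi^n(0)^2$. Every parameter at which $0$ is
periodic is therefore a Wieferich prime. Here $\alpha$ is active exactly on
the boundary of the Mandelbrot set, where no parameter is stable.
\end{example}

We can also replace the preperiodic points by the backward orbit of a given
point. The \emph{postcritical set} of a rational map is the closure of the
union of the forward orbits of its critical values.

\begin{thm}\label{thm:target}
Let $\beta:\Lambda\to\bP^1$ be a morphism over $\Qbar$. Suppose that $\alpha$
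is active at a stable parameter $\lambda_0$ and that $\beta(\lambda_0)$ is
not in the postcritical set of $\varphi_{\lambda_0}$. Then there is a finite
set of primes $S$ such that $i_\fp(\varphi^n(\alpha),\beta)\leq1$ for all
$\fp\notin S$ and all $n$ with $\varphi^n(\alpha)\neq\beta$.
\end{thm}

A critical point is never active at a stable parameter. For critical points
we prove the following substitute.

\begin{thm}\label{thm:critical}
Let $\alpha$ be a critical point of $\varphi$ which is active at $\lambda_0$.
Suppose that $\varphi_{\lambda_0}$ has $2d-2$ distinct critical points, and
that the other $2d-3$ have infinite, pairwise disjoint orbits which converge
to attracting cycles with nonzero multipliers. Then for all but finitely many
primes $\fp$, if $\alpha$ has portrait $(m,n)$ modulo $\fp$, then
$i_\fp(\varphi^{m+n}(\alpha),\varphi^m(\alpha))=1$.
\end{thm}

These results do not classify the pairs with finitely many Wieferich primes.
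Outside the setting of Theorem~\ref{thm:critical}, we prove nothing when
$\alpha$ is active only at unstable parameters for every embedding of $\Qbar$
in $\C$. We also give no bound for the number of exceptional primes.

Each proof has two steps. First we find an open set of parameters which
contains an active parameter and no tangency. Here the motion of the Julia
set plays the part that the Betti foliation plays in \cite{CDMZ,UU22}, and we
use the instability of tangencies with a lamination, due to Bedford, Lyubich
and Smillie \cite[Lemma~6.4]{BLS}. Then we show that if there were infinitely
many tangencies, a Galois conjugate of one of them would enter this open set.
This use of equidistribution follows Baker and DeMarco \cite{BD}.

Section~\ref{sec:eg} gives examples, and Section~\ref{sec:prelim} recalls
the facts that we need about active and stable parameters. The arithmetic
step is in Section~\ref{sec:YZ} and the analytic step is in
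Section~\ref{sec:motions}. We prove Theorems~\ref{thm:main}
and~\ref{thm:target} in Section~\ref{sec:proof main}, where we also allow
complex coefficients, and Theorem~\ref{thm:critical} in
Section~\ref{sec:proof critical}.

\section{Examples}\label{sec:eg}

We use the fact, recalled in Section~\ref{sec:prelim}, that $\alpha$ is
active at a parameter where it lands on a repelling cycle, unless it does so
identically.

\subsection{Elliptic surfaces}
Let $P$ be a non-torsion section of a non-isotrivial elliptic surface. Let
$\varphi$ be the map with $\varphi(x(Q))=x(2Q)$ and let $\alpha=x(P)$. All
critical points of $\varphi$ are preperiodic, so every parameter is stable.
By \cite[Theorem~1.1]{DeM16}, the point $\alpha$ is active somewhere. Away
from the finitely many parameters where $2P=0$, a Wieferich prime is the same
as a tangency between $P$ and a torsion multisection. Thus
Theorem~\ref{thm:main}, or Corollary~\ref{cor:complex} over $\C$, recovers
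the finiteness theorem quoted above.

\subsection{Deformations of a power map}
Suppose that $\varphi_{\lambda_0}(z)=z^d$ and that $\alpha(\lambda_0)$ is a
root of unity. Since $z^d$ is hyperbolic, $\lambda_0$ is stable. Hence
Theorem~\ref{thm:main} applies unless $\alpha$ is preperiodic, and so does
Theorem~\ref{thm:target} for every $\beta$ with
$\beta(\lambda_0)\neq0,\infty$.

For instance, take $\varphi(z)=z^3+tz$ and $\alpha=1$. At $t=0$ every
multiplier is $0$ or a positive power of $3$, so no multiplier of $\varphi$
is a root of unity. The critical points $\pm\sqrt{-t/3}$ are not
preperiodic, since their iterates have poles of unbounded order at
$t=\infty$. By Corollary~\ref{cor:squarefree}, the multiple roots of all the
polynomials $\varphi^{m+n}(1)-\varphi^m(1)\in\Z[t]$ form a finite set.

\subsection{Quadratic rational maps}
An attracting cycle with nonzero multiplier attracts a critical point with
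infinite orbit, and that critical point is passive. So for $d=2$,
Theorem~\ref{thm:critical} only requires such a cycle at a parameter where
$\alpha$ is active. For instance, let
\[
f(z)=2z+\frac2z-\frac{11}3.
\]
The fixed point $\infty$ has multiplier $1/2$. The critical point $1$ has
orbit $1\mapsto1/3\mapsto3\mapsto3$, and $f'(3)=16/9$. The theorem applies to
every family through $f$ in which this critical point is marked and is not
identically preperiodic.

\section{Active and stable parameters}\label{sec:prelim}

\subsection{Active parameters}
Let $U\subset\Lambda(\C)$ be open and let $g:U\to\bP^1$ be holomorphic. We
write $\varphi^n(g)$ for $\lambda\mapsto\varphi^n_\lambda(g(\lambda))$, and
we apply Definition~\ref{def:active} to $g$ as well. Differences of such maps
are taken in a local coordinate on $\bP^1$. The following facts hold in any
holomorphic family, and so also on a disc in $U$.

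\begin{itemize}
\item[(A1)] Let $F_\lambda$ and $\tilde g$ be homogeneous lifts of
$\varphi_\lambda$ and $g$. Then
$G=\lim d^{-n}\log\|F_\lambda^n(\tilde g(\lambda))\|$ is continuous and
plurisubharmonic, and the support of $T_g=dd^cG$ is the set of parameters at
which $g$ is active \cite[Theorem~9.1]{DeM03}.
\item[(A2)] Say that $g$ is \emph{properly prerepelling} at $\lambda_0$ if,
for some $N$ and some repelling periodic point $\gamma(\lambda)$ depending
holomorphically on $\lambda$, the function $\varphi^N(g)-\gamma$ vanishes at
$\lambda_0$ but not identically. Then $g$ is active at $\lambda_0$. By
Montel's theorem, such parameters are dense among those where $g$ is active.
See \cite[Section~2]{DF}; the proofs do not use that $g$ is critical.
\end{itemize}

Call a parameter \emph{generic} if it lies on no proper subvariety of
$\Lambda$ defined over $\Qbar$. Near a generic parameter, every hypersurface
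of $\Lambda\times\bP^1$ which is defined over $\Qbar$ and finite over
$\Lambda$ is a disjoint union of holomorphic graphs. A current with
continuous potential gives no mass to a proper subvariety. Hence, by (A1),
generic parameters are dense among those at which $\alpha$ is active.

\subsection{Stable parameters}
A \emph{stable ball} is a coordinate ball $U$ over which the Julia set moves
holomorphically. This means that
\[
\cJ=\{(\lambda,z):\lambda\in U,\ z\in J_\lambda\}
\]
is a disjoint union of graphs of holomorphic maps $\gamma:U\to\bP^1$, called
\emph{leaves}, and that $\varphi(\gamma)$ is a leaf whenever $\gamma$ is. By
the $\lambda$-lemma, $\cJ$ is closed, and a leaf depends continuously on its
value at any one parameter. A leaf which is preperiodic at one parameter has
the same portrait at all parameters. The multiplier of a periodic leaf has
modulus at least $1$ on $U$. By the minimum principle, a leaf which is
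repelling at one parameter is repelling throughout.

Stable parameters form an open dense set \cite{Lyu,MSS}. By
\cite[Theorem~4.2]{McM}, each of the following is equivalent to the stability
of $\lambda_0$.
\begin{itemize}
\item[(S1)] The periods of the attracting cycles are bounded near
$\lambda_0$.
\item[(S2)] At parameters near $\lambda_0$, every indifferent cycle is
persistently indifferent.
\item[(S3)] All critical points are passive at $\lambda_0$. Here one assumes
that they are given by holomorphic maps, as they are after a proper
surjective base change.
\end{itemize}

\section{A theorem of Yuan and Zhang and its consequences}\label{sec:YZ}

Let $h$ be the absolute Weil height, and let $h_\Lambda\geq0$ be an ample
height on a projective closure of $\Lambda$. Given invertible regular
functions $u_1,\ldots,u_{r-1}$ on $\Lambda$, put
\[
\hhat(\lambda)=\hhat_{\varphi_\lambda}(\alpha(\lambda))
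 +\sum_{j=1}^{r-1}h(u_j(\lambda)),\qquad
\mu=\Big(T_\alpha+\sum_{j=1}^{r-1}dd^c\log^+|u_j|\Big)^{r},
\]
where $\hhat_{\varphi_\lambda}$ is the canonical height. If $\Lambda$ is a
curve, there are no $u_j$ and $\mu=T_\alpha$.

The next statement is \cite[Theorems~6.2.2 and~6.2.3]{YZ}; see also
\cite{Gau}. It is applied to the family of maps
$(\varphi_\lambda,z^d,\ldots,z^d)$ of $(\bP^1)^r$ and to the section
$(\alpha,u_1,\ldots,u_{r-1})$. The condition $\mu\neq0$ says that this
section is non-degenerate.

\begin{thm}[Yuan--Zhang]\label{thm:YZ}
Let $k$ be a number field over which these data are defined, and suppose that
$\mu\neq0$.
\begin{itemize}
\item[(a)] There is a constant $C_1$ such that
$h_\Lambda\leq C_1(\hhat+1)$ on the algebraic points of a dense Zariski open
subset of $\Lambda$.
\item[(b)] Let $(x_i)$ be a sequence in $\Lambda(\Qbar)$ with
$\hhat(x_i)\to0$, such that each proper subvariety contains only finitely
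many terms. Then the $\Gal(\Qbar/k)$-orbits of the $x_i$ are equidistributed
in $\Lambda(\C)$ for the probability measure proportional to $\mu$.
\end{itemize}
\end{thm}

We say that a set of primes is \emph{Galois stable} if it is stable under
$\Gal(\Qbar/k)$ for some number field $k$ over which $\Lambda$ is defined.

\begin{prop}\label{prop:galois}
Let $\Sigma$ be an infinite Galois stable set of primes. Assume one of the
following.
\begin{itemize}
\item[(i)] The point $\alpha$ is preperiodic modulo every $\fp\in\Sigma$.
\item[(ii)] There is $\beta\in\bP^1(K)$ such that, for every
$\fp\in\Sigma$, some $n$ satisfies $\varphi^n(\alpha)\neq\beta$ and
$i_\fp(\varphi^n(\alpha),\beta)>0$.
\end{itemize}
Then every open set $V\subset\Lambda(\C)$ which contains a parameter where
$\alpha$ is active meets some $\fp\in\Sigma$.
\end{prop}

\begin{proof}
By (A2), there are $\lambda_1\in V$ and a function
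$b=\varphi^N(\alpha)-\gamma$, with $\gamma$ repelling periodic, which
vanishes at $\lambda_1$ but not identically. Choose $u_1,\ldots,u_r\in K$
which are regular at $\lambda_1$ and give analytic coordinates there. After
an affine change with rational coefficients, we may assume that
$u_j(\lambda_1)\neq0$ for all $j$, and that $b$ does not vanish identically
on any coordinate axis through $\lambda_1$.

Shrink $\Lambda$ around $\lambda_1$ so that $(u_1,\ldots,u_r)$ is an \'etale
map to $\mathbb G_m^r$. On each prime, some $r-1$ of the $u_j$ are then
algebraically independent. After renumbering, there are distinct
$\fp_1,\fp_2,\ldots\in\Sigma$ on which $u_1,\ldots,u_{r-1}$ are algebraically
independent.

By Hurwitz's theorem, there is a coordinate polydisc $W\times\Delta\subset V$
about $\lambda_1$, with $W\subset\C^{r-1}$, such that $b$ has an isolated
zero on $\{w\}\times\Delta$ for every $w\in W$. By (A1) and (A2), the
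restriction of $T_\alpha$ to this disc has positive mass $M(w)$. Multiply
$u_1,\ldots,u_{r-1}$ by algebraic constants so that $(1,\ldots,1)\in W$. The
measure $dd^c\log^+|u|$ is Haar measure on the unit circle. Hence
\[
\mu(V)\geq\int_{W\times\Delta}T_\alpha\wedge
 \bigwedge_{j=1}^{r-1}dd^c\log^+|u_j|
 =\int_{W\cap(S^1)^{r-1}}M(w)\,dw>0.
\]

The map $(u_1,\ldots,u_{r-1}):\fp_i\to\mathbb G_m^{r-1}$ is dominant and
generically finite. So the points of $\fp_i$ at which these functions are all
roots of unity are Zariski dense in $\fp_i$. There are only countably many
subvarieties of $\Lambda$ over $\Qbar$, and each proper one contains finitely
many $\fp_i$. Passing to a subsequence, we can therefore choose such points
$x_i\in\fp_i$ so that each proper subvariety contains finitely many of them.

In case (i) we have $\hhat(x_i)=0$. In case (ii), let $n_i$ be an integer
attached to $\fp_i$. Then $n_i\to\infty$, because each $n$ accounts for
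finitely many primes. By \cite[Theorem~3.1]{CS}, we have
$\hhat_{\varphi_\lambda}(\beta(\lambda))\leq C_2(h_\Lambda(\lambda)+1)$ on a
dense Zariski open set. Together with Theorem~\ref{thm:YZ}(a), this gives, for
large $i$,
\[
\hhat(x_i)=d^{-n_i}\,\hhat_{\varphi_{x_i}}(\beta(x_i))
 \leq C_3\,d^{-n_i}\big(\hhat(x_i)+1\big).
\]
Thus $\hhat(x_i)\to0$ in both cases.

Take $k$ large enough that $\Gal(\Qbar/k)$ preserves $\Sigma$. By
Theorem~\ref{thm:YZ}(b), some conjugate of $x_i$ over $k$ lies in $V$ when
$i$ is large. It lies on a conjugate of $\fp_i$, which belongs to $\Sigma$.
\end{proof}

\section{Holomorphic motions and their consequences}\label{sec:motions}

\begin{lemma}\label{lem:leaf}
Let $U$ be a stable ball, let $g:U\to\bP^1$ be holomorphic, and let
$\lambda_1\in U$. Then $g$ is active at $\lambda_1$ if and only if
$g(\lambda_1)\in J_{\lambda_1}$ and $g$ is not a leaf.
\end{lemma}

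\begin{proof}
The leaves form a normal family, so each of them is passive. If
$g(\lambda_1)\notin J_{\lambda_1}$, then the graphs of all $\varphi^n(g)$
avoid $\cJ$ over a neighborhood of $\lambda_1$. In particular they avoid
three leaves, and $g$ is passive by Montel's theorem.

Now suppose that $g(\lambda_1)=\gamma(\lambda_1)$ for a leaf $\gamma\neq g$.
Repelling periodic points are dense in $J_{\lambda_1}$, so there are
repelling periodic leaves $\gamma_k\to\gamma$. For large $k$ we have
$g\neq\gamma_k$, and by Hurwitz's theorem $g-\gamma_k$ has zeros tending to
$\lambda_1$. By (A2), $g$ is active at these zeros, and hence at $\lambda_1$.
\end{proof}

We say that $\alpha$ is \emph{tangent} to $g$ at $\lambda$ if both
$\alpha-g$ and its differential vanish at $\lambda$. The next lemma is a form
of \cite[Lemma~6.4]{BLS}.

\begin{lemma}\label{lem:transversal}
Suppose that $\alpha$ is active at some point of a stable ball $U$. Then
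there is $\lambda_1\in U$ at which $\alpha$ is active and meets a leaf
without being tangent to it.
\end{lemma}

\begin{proof}
Let $\alpha$ be active at $\lambda_0\in U$. By Lemma~\ref{lem:leaf}, there is
a leaf $\gamma$ such that $b=\alpha-\gamma$ vanishes at $\lambda_0$ but not
identically. Since Julia sets are perfect, there are leaves
$\gamma_k\neq\gamma$ with $\gamma_k\to\gamma$. On a small ball about
$\lambda_0$, the functions $v_k=\gamma_k-\gamma$ have no zeros and tend to
$0$ uniformly. By Hurwitz's theorem, there are $y_k\to\lambda_0$ with
$b(y_k)=v_k(y_k)$. Put $\epsilon_k=|b(y_k)|$, so that $\epsilon_k>0$ and
$\epsilon_k\to0$.

For large $k$, the function $-\log|v_k|$ is positive and harmonic on this
ball. Harnack's gradient estimate gives
\[
\|dv_k(y_k)\|\leq C_4\,\epsilon_k\log(1/\epsilon_k).
\]
On the other hand, \L ojasiewicz's gradient inequality \cite{Loj} gives
$\theta\in(0,1)$ and $C_5>0$ such that $\|db\|\geq C_5|b|^\theta$ near
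$\lambda_0$. Hence $\|db(y_k)\|\geq C_5\epsilon_k^\theta$. For large $k$, the
function $\alpha-\gamma_k=b-v_k$ therefore vanishes at $y_k$ with nonzero
differential. By Lemma~\ref{lem:leaf}, $\alpha$ is active at $y_k$, and we
take $\lambda_1=y_k$.
\end{proof}

\begin{cor}\label{cor:no tangency}
Let $U$ and $\lambda_1$ be as in Lemma~\ref{lem:transversal}. Let
$g_k:U\to\bP^1$ be holomorphic maps converging locally uniformly to a map $g$
which is passive at $\lambda_1$. Then there is no sequence $y_k\to\lambda_1$
such that $\alpha$ is tangent to $g_k$ at $y_k$ for all $k$.
\end{cor}

\begin{proof}
Otherwise $\alpha$ is tangent to $g$ at $\lambda_1$. In particular,
$g(\lambda_1)=\alpha(\lambda_1)\in J_{\lambda_1}$. By Lemma~\ref{lem:leaf},
$g$ is the leaf through this point, contrary to the choice of $\lambda_1$.
\end{proof}

The preperiodic points in the Julia set lie on leaves. We also need to follow
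those in the Fatou set, which can collide at stable parameters.

\begin{prop}\label{prop:graphs}
Let $\lambda_0$ be stable and generic. There is a stable ball $U$ about
$\lambda_0$ over which $\bigcup_{m,n}\cP_{m,n}$ is a disjoint union of
holomorphic graphs. Over $U$, each $\cP_{m,n}$ is the union of finitely many
of these graphs.
\end{prop}

\begin{proof}
\emph{Step 1: periodic points.}
The periods of the non-repelling cycles are bounded near $\lambda_0$. For
attracting cycles this is (S1). By (S2), an indifferent periodic point lies
on a component of some $\cP_{0,n}$ along which the multiplier is constant.
Each such component gives an indifferent periodic point of
$\varphi_{\lambda_0}$. Different components give different points, because
$\lambda_0$ is generic. Since $\varphi_{\lambda_0}$ has finitely many
indifferent cycles, there are finitely many such components.

Choose $\ell$ divisible by all these periods, and then enlarge $\ell$ and
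choose $M$ so that every preperiodic critical point of $\varphi_{\lambda_0}$
lies on $\cP_{M,\ell}$. Take a stable ball $U$ about $\lambda_0$ on which the
bound on the periods holds, and over which $\cP_{M,\ell}$ and the critical
hypersurface are each a disjoint union of graphs. A periodic point outside
$\cP_{M,\ell}$ is repelling, so it lies on a periodic leaf whose period does
not divide $\ell$. Let $\cQ$ be the union, over $U$, of $\cP_{M,\ell}$ and
these leaves. It is a forward invariant disjoint union of graphs, and it
contains all periodic points.

\emph{Step 2: critical points.}
Let $c:U\to\bP^1$ be a critical point. If $c(\lambda_0)$ is preperiodic, then
$c$ is one of the graphs of $\cQ$, by genericity. We claim that otherwise
$c(\lambda)$ is not preperiodic for any $\lambda$ near $\lambda_0$.

By (S3) and Lemma~\ref{lem:leaf}, $c$ is a leaf or its graph avoids $\cJ$.
The claim is clear for a leaf. So suppose that $c$ avoids $\cJ$ and that
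$c(\lambda')$ is preperiodic for some $\lambda'\in U$. Then some
$w=\varphi^N(c)$ agrees at $\lambda'$ with a graph $q$ of $\cP_{0,\ell}$.
This graph is passive and is not a leaf, so it also avoids $\cJ$.

For every $\lambda\in U$, the points $w(\lambda)$ and $q(\lambda)$ lie in the
same Fatou component. To see this, restrict the motion to the disc cut out of
$U$ by a complex line through $\lambda'$ and $\lambda$. By \cite{Slo}, it
extends to a continuous family of homeomorphisms $H_y$ of $\bP^1$ with
$H_y(J_{\lambda'})=J_y$. The points $H_y^{-1}(w(y))$ and $H_y^{-1}(q(y))$
vary continuously in the complement of $J_{\lambda'}$ and agree at
$y=\lambda'$. So they stay in one component.

The multiplier of $\varphi^\ell$ at $q$ has modulus at most $1$ on $U$. If
the modulus equals $1$ somewhere, then the multiplier is constant, and
$q(\lambda)$ is always the center of a Siegel disc. It is the only
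preperiodic point in that disc.

Otherwise $q(\lambda_0)$ is attracting. Choose a small disc $\Delta$ about it
such that $\varphi_{\lambda_0}^\ell(\overline\Delta)\subset\Delta$ and such
that $q(\lambda_0)$ is its own only preimage under $\varphi_{\lambda_0}^\ell$
in $\overline\Delta$. By genericity, the local degree of
$\varphi_\lambda^\ell$ at $q(\lambda)$ is constant near $\lambda_0$. So both
properties persist near $\lambda_0$, and $q(\lambda)$ is the only preperiodic
point in $\Delta$. After increasing $N$ by a multiple of $\ell$, we have
$w(\lambda)\in\Delta$ near $\lambda_0$.

In both cases, for $\lambda$ near $\lambda_0$, the point $c(\lambda)$ can be
preperiodic only if $w(\lambda)=q(\lambda)$. Since
$w(\lambda_0)\neq q(\lambda_0)$, the claim follows. Shrink $U$ accordingly.

\emph{Step 3: preimages.}
We show by induction on $m$ that $\varphi^{-m}(\cQ)$, which contains $\cQ$,
is a disjoint union of graphs. Let $g$ be one of the graphs of
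$\varphi^{-m}(\cQ)$. By Step~2, each critical value is either a graph of
$\cQ$ or nowhere preperiodic. So it is equal to $g$ or disjoint from $g$. The
multiplicities of the critical points are constant on $U$. Hence the number
of distinct solutions of $\varphi_\lambda(z)=g(\lambda)$ does not depend on
$\lambda$. These solutions form an unramified covering of the ball $U$, that
is, a disjoint union of graphs. This completes the induction.

The increasing union of the sets $\varphi^{-m}(\cQ)$ is
$\bigcup\cP_{m,n}$. Its graphs are disjoint, and $\varphi$ maps each of them
to another. So the portrait is constant along each graph, which gives the
last assertion.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:target}}
\label{sec:proof main}

\subsection{Preperiodic points}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Stability is an open condition, so $\alpha$ is active at a stable generic
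parameter $\lambda_0$. Let $U$ be given by Proposition~\ref{prop:graphs}, and
let $\cG$ be the set of maps $U\to\bP^1$ whose graphs appear there. These
graphs are pairwise disjoint, so $\cG$ is a normal family by Montel's
theorem. Moreover, $\varphi(\cG)\subset\cG$. If $g$ lies in the compact
closure of $\cG$, then so do all $\varphi^n(g)$, and hence $g$ is passive.

Choose $\lambda_1\in U$ by Lemma~\ref{lem:transversal}. By normality and
Corollary~\ref{cor:no tangency}, there is a neighborhood $V\subset U$ of
$\lambda_1$ on which $\alpha$ is not tangent to any member of $\cG$. Near a
point of its support in $V$, the divisor $\alpha^*\cP_{m,n}$ is the divisor
of $\alpha-g$ for a single $g\in\cG$. It is therefore reduced on $V$. So no
Wieferich prime meets $V$. The Wieferich primes form a Galois stable set
satisfying condition (i) of Proposition~\ref{prop:galois}, and $\alpha$ is
active at $\lambda_1$. Hence this set is finite, which proves (a).

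The primes in (b) also form a Galois stable set satisfying (i). None of them
meets $U$, since every $\cP_{m,n}$ is unramified over $U$. So this set is
finite as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:squarefree}]
Let $D_{m,n}$ be the divisor on $\Lambda\times\bP^1$ obtained by pulling back
the diagonal by $(\varphi^{m+n},\varphi^m)$. It is finite over $\Lambda$, so
its multiplicities can be read on the generic fiber. The multiplicity at
$z\in\bP^1(\overline K)$ is the product of two numbers: the local degree of
$\varphi^m$ at $z$, and the multiplicity of $\varphi^m(z)$ as a fixed point
of $\varphi^n$.

The second number is $1$, because no multiplier is a root of unity. If the
first exceeds $1$, then the orbit of $z$ contains a preperiodic critical
point. That point is exceptional, and hence so is $z$. Thus $D_{m,n}$ agrees
with $\cP_{m,n}$ away from the closure of the exceptional points, of which
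there are at most two. Take $S$ to consist of the Wieferich primes and the
finitely many primes at which $\alpha$ meets this closure.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
Suppose that $\alpha+s_0$ is active somewhere. By (A2), there are
$\lambda_1$, $N$ and a repelling periodic point $\gamma$ such that
\[
b(\lambda,s)=\varphi_\lambda^N(\alpha(\lambda)+s)-\gamma(\lambda)
\]
vanishes at $(\lambda_1,s_0)$, while $b(\cdot,s_0)$ is not identically zero.
Then $b(\cdot,s)$ is not identically zero for $s$ near $s_0$, so $\alpha+s$
is active at each of its zeros near $\lambda_1$.

If $\alpha+s_0$ is active at a stable parameter, we can take $\lambda_1$
stable. By Hurwitz's theorem, $b(\cdot,s)$ has a stable zero for all $s$ near
$s_0$. This proves openness.

In general, choose stable parameters $y_k\to\lambda_1$. Since
$b(\lambda_1,\cdot)$ is not constant, Hurwitz's theorem gives $s_k\to s_0$
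with $b(y_k,s_k)=0$. So $s_0$ is in the closure of our set. By
\cite[Theorem~1.1]{DeM16}, in a non-isotrivial algebraic family every marked
point is preperiodic or active somewhere. Only countably many $\alpha+s_0$
are preperiodic, and density follows.
\end{proof}

\subsection{Backward orbits}

\begin{proof}[Proof of Theorem~\ref{thm:target}]
By (S3), the critical orbits depend equicontinuously on the parameter near
$\lambda_0$. Hence there is a stable ball $U$ about $\lambda_0$ on which
$\beta(\lambda)$ is not a critical value of any iterate of
$\varphi_\lambda$. For each $n$, the solutions of
$\varphi_\lambda^n(z)=\beta(\lambda)$ over $U$ then form $d^n$ disjoint
graphs. Let $\cG_n$ be the set of the corresponding maps $U\to\bP^1$.

Choose a repelling cycle of $\varphi_{\lambda_0}$ of length at least $3$
which does not contain $\beta(\lambda_0)$. Shrink $U$ so that $\beta$ avoids
the leaves through this cycle. Then all members of $\bigcup_n\cG_n$ avoid
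these leaves, so they form a normal family. Suppose that $g_k\in\cG_{n_k}$
converges to $g$ and that $n_k\to\infty$. For each $j$, the map
$\varphi^j(g)$ is the limit of the maps $\varphi^j(g_k)\in\cG_{n_k-j}$. Hence
$g$ is passive.

Choose $\lambda_1\in U$ by Lemma~\ref{lem:transversal}. By
Corollary~\ref{cor:no tangency}, there are an integer $n_0$ and a
neighborhood $V\subset U$ of $\lambda_1$ on which $\alpha$ is not tangent to
any member of $\cG_n$ with $n\geq n_0$. Near each of its zeros in $V$, the
function $\varphi^n(\alpha)-\beta$ is a unit times $\alpha-g$ for some
$g\in\cG_n$. So its divisor is reduced on $V$ when $n\geq n_0$.

Let $\Sigma$ be the set of primes with
$i_\fp(\varphi^n(\alpha),\beta)\geq2$ for some $n\geq n_0$ such that
$\varphi^n(\alpha)\neq\beta$. It is Galois stable, it satisfies condition
(ii) of Proposition~\ref{prop:galois}, and none of its members meets $V$.
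Hence it is finite. The integers $n<n_0$ contribute finitely many more
primes.
\end{proof}

\subsection{Complex coefficients}
Since $\Lambda$ may have any dimension, we can treat transcendental
coefficients as extra parameters. We need a form of stability which persists
when they vary.

\begin{cor}\label{cor:complex}
Let $\Lambda$, $\varphi$ and $\alpha$ be defined over $\C$, and let $\alpha$
be active at $\lambda_0$. Suppose that the critical hypersurface is a union
$C'\cup C''$ of closed subvarieties, where $C'\subset\cP_{M,\ell}$ for some
$(M,\ell)$ and every point of $C''$ over $\lambda_0$ lies in an attracting
basin. Then $(\varphi,\alpha)$ has only finitely many Wieferich primes.
\end{cor}

\begin{proof}
Choose a finitely generated $\Qbar$-algebra $R\subset\C$ over which the data,
the decomposition and the inclusion are defined. After inverting an element
of $R$, we obtain a model whose total space $\Lambda'$ is as in
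Section~\ref{sec:intro}. The set $\Lambda(\C)$ is a fiber of
$\Lambda'(\C)\to(\operatorname{Spec}R)(\C)$, so $\alpha$ is still active at
$\lambda_0$ in $\Lambda'$.

Every attracting cycle attracts a critical point. Near $\lambda_0$ in
$\Lambda'(\C)$, the points of $C''$ are attracted to the continuations of the
same cycles as at $\lambda_0$, and those of $C'$ land on cycles of period
dividing $\ell$. So (S1) holds, and Theorem~\ref{thm:main} applies to
$\Lambda'$. Extension of the ground field preserves reducedness in
characteristic $0$. Therefore every Wieferich prime of $\Lambda$ is a
component of the restriction of a Wieferich prime of $\Lambda'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:critical}}\label{sec:proof critical}

Here the motion of the Julia set is replaced by quasiconformal deformations
supported in the attracting basins, as in \cite{MS}. For cubic polynomials,
Dujardin \cite{Duj09} uses such deformations to laminate the bifurcation
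current.

Let $\Rat_d$ be the space of complex rational maps of degree $d$, which has
dimension $2d+1$. We quote two results. The first is
\cite[Theorem~0.1]{Duj13}: near any parameter where a marked critical point
$\alpha$ is active, there is one where some function
$\varphi^N(\alpha)-\gamma$, with $\gamma$ repelling periodic, vanishes with
nonzero differential. The second is a case of the transversality theorem for
critical relations \cite{Eps,LSvS}.

\begin{thm}[Epstein; Levin--Shen--van Strien]\label{thm:Epstein}
Let $f\in\Rat_d$ have simple critical points. Suppose that one of them,
$c(f)$, has portrait $(m,n)$, and that the others have infinite, pairwise
disjoint orbits. Then the function
\[
R_{m,n}(g)=g^{m+n}(c(g))-g^m(c(g)),
\]
defined for $g$ near $f$ in $\Rat_d$, has nonzero differential at $f$.
\end{thm}

The next lemma shows that the kernels of these differentials are controlled
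uniformly in $(m,n)$.

\begin{lemma}\label{lem:hyperplanes}
Let $f_1\in\Rat_d$ have simple critical points. Suppose that one of them,
$c(f_1)$, lands on a repelling cycle, and that the others have infinite,
pairwise disjoint orbits converging to attracting cycles with nonzero
multipliers. For $f$ near $f_1$ there are hyperplanes
$E_f\subset T_f\Rat_d$ with the following properties.
\begin{itemize}
\item[(a)] $E_f$ is the tangent space at $f$ of a local submanifold along
which the maps are quasiconformally conjugate to $f$, by conjugacies that
respect the critical point $c$.
\item[(b)] $E_f\to E_{f_1}$ as $f\to f_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Each attracting cycle of $f_1$ attracts one of the other $2d-3$ critical
points. Follow these cycles for $f$ near $f_1$. If one of them has multiplier
$\rho(f)$, then its Koenigs coordinate defines an $f$-invariant holomorphic
map from its basin, minus the grand orbit of the cycle, to the torus
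$\C^*/\rho(f)^{\Z}$. Let $X_f$ be the disjoint union of these tori, and let
$\pi_f$ be the resulting map to $X_f$.

The other critical points give $2d-3$ distinct marked points on $X_f$, with
at least one on each torus. So the Teichm\"uller space $\mathcal T$ of the
marked surface has dimension $2d-3$. Multipliers and Koenigs coordinates
depend holomorphically on $f$. We thus get a holomorphic map $\Pi$ from a
neighborhood of $f_1$ to $\mathcal T$, invariant under conjugation by
M\"obius transformations near the identity.

Choose a small disc in each torus of $X_{f_1}$. A meromorphic quadratic
differential which vanishes on these discs is zero. By duality, there are
smooth Beltrami differentials $\nu_1,\ldots,\nu_{2d-3}$, compactly supported
in the discs, whose classes form a basis of the tangent space of $\mathcal T$
at $\Pi(f_1)$. Lift each disc to $\C^*$. For $f$ near $f_1$ the lifts embed
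in $X_f$, so we may regard the $\nu_j$ as Beltrami differentials on $X_f$.

For small $w\in\C^{2d-3}$, let $\mu_{f,w}$ equal $\pi_f^*(\sum w_j\nu_j)$ on
the domain of $\pi_f$ and $0$ elsewhere. It is $f$-invariant, and its norm is
at most $1/2$. Let $H_{f,w}$ be the quasiconformal homeomorphism with this
Beltrami coefficient which fixes $0$, $1$ and $\infty$. For
$A\in\PGL_2(\C)$ near the identity $I$, put
\[
\Psi_f(w,A)=A\circ H_{f,w}\circ f\circ H_{f,w}^{-1}\circ A^{-1}\in\Rat_d.
\]
The map $\Psi_f$ is holomorphic by the Ahlfors--Bers theorem \cite{AB,MS},
and $\Psi_f(0,I)=f$. Let $E_f$ be the image of its differential at $(0,I)$.

By construction, $\Pi(\Psi_{f_1}(w,A))$ is the Teichm\"uller class of
$\sum w_j\nu_j$. Hence a vector in the kernel of $d\Psi_{f_1}$ has no
$w$-component. Since $f_1$ has a finite automorphism group, it has no
$A$-component either. So $d\Psi_{f_1}$ is injective at $(0,I)$, and
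$\dim E_{f_1}=(2d-3)+3=2d$.

The map $f_1$ is subhyperbolic and has an attracting cycle. Its Fatou set is
therefore the union of the basins above, and its Julia set has area zero
(this follows from \cite[Theorem~3.9]{McM}). On the domain of $\pi_{f_1}$,
the maps $\pi_f$ converge locally uniformly to $\pi_{f_1}$ in Koenigs
coordinates as $f\to f_1$. So $\mu_{f,w}\to\mu_{f_1,w}$ almost everywhere. It
follows that $H_{f,w}\to H_{f_1,w}$ uniformly on the sphere \cite{AB}, and
that $\Psi_f\to\Psi_{f_1}$ pointwise.

When $f$ is near $f_1$ and $(w,A)$ is near $(0,I)$, the homeomorphisms
$A\circ H_{f,w}$ are uniformly close to the identity. So the maps $\Psi_f$
take values in a fixed bounded chart of $\Rat_d$. By Vitali's theorem their
differentials converge. Thus $d\Psi_f$ is injective at $(0,I)$ for $f$ near
$f_1$, and both (a) and (b) follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
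The assumption on the other critical points says that they define distinct
points of the quotient tori, so it holds near $\lambda_0$. By Dujardin's
theorem, there is a nearby $\lambda_1$ at which some
$\varphi^N(\alpha)-\gamma$ vanishes with nonzero differential, where $\gamma$
is repelling periodic. Apply Lemma~\ref{lem:hyperplanes} to
$f_1=\varphi_{\lambda_1}$. Let $L_\lambda\subset T_{\varphi_\lambda}\Rat_d$
be the image of the tangent space of $\Lambda$ at $\lambda$.

Continue $\gamma$ to a neighborhood of $f_1$ in $\Rat_d$. By
Lemma~\ref{lem:hyperplanes}(a), the differential of
$g\mapsto g^N(c(g))-\gamma(g)$ vanishes on $E_{f_1}$. It does not vanish on
$L_{\lambda_1}$, so $L_{\lambda_1}\not\subset E_{f_1}$. By
Lemma~\ref{lem:hyperplanes}(b), there is a neighborhood $V$ of $\lambda_1$ on
which
\begin{equation}\label{eq:not contained}
L_\lambda\not\subset E_{\varphi_\lambda}.
\end{equation}
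We take $V$ small enough that the assumption on the other critical points
holds throughout $V$.

Suppose that $\lambda\in V$ and that $\alpha(\lambda)$ has portrait $(m,n)$.
The differential of $R_{m,n}$ at $\varphi_\lambda$ vanishes on
$E_{\varphi_\lambda}$, and it is nonzero by Theorem~\ref{thm:Epstein}. So its
kernel is $E_{\varphi_\lambda}$. By \eqref{eq:not contained}, the function
$\varphi^{m+n}(\alpha)-\varphi^m(\alpha)$ has nonzero differential at
$\lambda$.

Let $\Sigma$ be the set of primes for which the conclusion of the theorem
fails. Let $\fp\in\Sigma$, and let $(m,n)$ be the portrait of $\alpha$ modulo
$\fp$. Then $\alpha(\lambda)$ has this portrait on a dense Zariski open
subset of $\fp$, and the differential above vanishes along $\fp$. Hence
$\fp$ does not meet $V$. The set $\Sigma$ is Galois stable, and $\alpha$ is
active at $\lambda_1$ by (A2). By Proposition~\ref{prop:galois}, $\Sigma$ is
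finite.
\end{proof}

\end{document}
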